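\documentclass[a4paper]{article}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
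\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Stochastic mean curvature flow with spatially correlated noise on Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that level set mean curvature flow on a closed Riemannian manifold is well posed for all times, in every dimension, when the normal velocity is perturbed by Gaussian noise that is white in time and has an arbitrary smooth covariance in space. This follows from a comparison principle for geometric equations driven by space-dependent, non-commuting Hamiltonians. The proof uses a distance function that is transported by the characteristics of the noise. As consequences we obtain Wong--Zakai convergence, a large deviation principle, and short-time well-posedness for rough second order equations with arbitrary smooth Hamiltonians.\\

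\textit{keywords}: stochastic mean curvature flow, pathwise viscosity solutions, comparison principle, Hamilton--Jacobi equation, rough paths, large deviations
\end{abstract}

\tableofcontents

\section{Introduction}\label{section:intro}

A basic result on moving interfaces is that motion by mean curvature can be continued uniquely past its singularities \cite{CGG91,ES91,Ilm92}. One writes the interface as a level set of a function $u$ and solves
\[
\partial_tu=|\nabla u|\operatorname{div}\frac{\nabla u}{|\nabla u|}
\]
in the viscosity sense. Models with thermal fluctuations, going back to \cite{KO82}, add a noise to the normal velocity, so that informally $V=-\kappa+\dot W(t,x)$. If $W(t,x)=\sum_ka_k(x)B^k_t$ with independent Brownian motions $B^k$, the level set equation becomes
\begin{equation}\label{eq:smcf}
\dd u+\sum_ka_k(x)|\nabla u|\circ\dd B^k_t=|\nabla u|\operatorname{div}\frac{\nabla u}{|\nabla u|}\,\dd t .
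\end{equation}

When the noise does not depend on $x$, equation \eqref{eq:smcf} in Euclidean space belongs to the theory of pathwise viscosity solutions of Lions and Souganidis \cite{LS98a,LS98b,LS00,Sou19}; see also \cite{DLN01,SY04,HRR17}. When it does, the available results concern other types of noise or special interfaces. They include transport noise \cite{Yip98,RW13}, vertical noise for planar graphs \cite{ER12}, and smooth planar curves for a short time \cite{Yok21}.

The general pathwise theory meets the same difficulty. First order equations with space-dependent Hamiltonians are treated under structure conditions in \cite{Sou19}. For second order equations, the uniqueness results that we know of require Hamiltonians that are linear in the gradient \cite{CFO11}, or a single signal multiplying the quadratic form of a Riemannian metric \cite{FGLS17}. Seeger \cite{See18} obtains existence for general Hamiltonians, given a comparison principle. None of these results applies to \eqref{eq:smcf}, and its well-posedness has remained open.\\

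The obstacle appears as soon as one doubles the variables. Write $H_k(x,p)=a_k(x)|p|$. At a maximum of $u(x,t)-v(y,t)-\Psi(x,y)$, the noise contributes
\begin{equation}\label{eq:obstacle}
\sum_k\big[H_k(x,\dd_x\Psi)-H_k(y,-\dd_y\Psi)\big]\dot B^k_t .
\end{equation}
For a deterministic forcing it is enough that the brackets are small. Here $\dot B$ is not integrable, and \eqref{eq:obstacle} has to be cancelled exactly.

Our starting point is the exact cancellation used by Kraaij, Redig and Versendaal \cite{KRV19} to prove large deviation principles on manifolds. For $\Psi=d^2$, the covectors $\dd_x\Psi$ and $-\dd_y\Psi$ are related by parallel transport along the connecting geodesic. The bracket therefore vanishes for every Hamiltonian that is invariant under parallel transport. Our $H_k$ are not invariant unless the $a_k$ are constant, and we restore the cancellation by letting the geometry move. The identity of \cite{KRV19} says that the differential of the distance is the graph of the geodesic flow $G^r$. We replace this flow by
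\[
\Phi_t\circ G^r\circ\Phi_t^{-1},
\]
where $\Phi_t$ is the flow of the stochastic characteristics on the cotangent bundle. The associated distance function absorbs \eqref{eq:obstacle} exactly. On a time interval that does not depend on the scale $r$, it also retains the second order estimates of the Riemannian distance, and these control the curvature term.

The idea of taking solutions of the doubled equation as test functions is due to Lions and Souganidis. In \cite{FGLS17} it is combined with the distance of a fixed metric, and with two different signals, to prove continuity of the solution map. Our notion of solution is a pathwise version of the set-theoretic ones in \cite{Son93,BS98,HW18}.\\

We prove that \eqref{eq:smcf} has a unique global solution for every smooth covariance, and that the solution is a continuous function of the path $\Phi$. To the best of our knowledge, this is the first global well-posedness result for \eqref{eq:smcf} with space-dependent noise. The method needs neither convexity nor commutation of the Hamiltonians. We work on closed manifolds, which includes the periodic Euclidean setting. Space-time white noise is not covered, and as in the deterministic theory a level set may develop an interior.

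Section \ref{section:notation} fixes notation and recalls the deterministic theory. Signals and solutions are defined in Section \ref{section:signals}, and the results are stated in Section \ref{section:main}. Section \ref{section:distance} constructs the transported distance and derives the main estimate, from which the results are deduced in Section \ref{section:proofs}. Two appendices contain the proofs of auxiliary facts on regular signals.

\section{Notation and basic notions}\label{section:notation}

\subsection{The cotangent bundle}

Throughout, $(M,g)$ is a connected closed Riemannian manifold of dimension $n\ge2$, with distance $d$. We write $T_0^*M$ for the cotangent bundle without its zero section, $S^*M$ and $SM$ for the unit cotangent and tangent bundles, and $\pi$ for the projections to $M$. A covector is denoted by $\xi$, or by $(x,p)$ in a chart. The Liouville form is $\lambda=p\cdot\dd x$.

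Let $G^r$ be the geodesic flow on $S^*M$. For small $r>0$, $x=\pi G^r\xi$ and $y=\pi\xi$, we have
\begin{equation}\label{eq:KRV}
d(x,y)=r,\qquad \dd_xd=G^r\xi,\qquad \dd_yd=-\xi .
\end{equation}
This is the parallel transport identity of \cite{KRV19}. The flow $G^r$ preserves $\lambda$, and $\lambda$ equals one on its generator. Hence
\begin{equation}\label{eq:dr}
\text{the pull-backs of $\lambda$ by $(\xi,r)\mapsto G^r\xi$ and $(\xi,r)\mapsto\xi$ differ by $\dd r$.}
\end{equation}

We fix $\rho_0>0$ below the injectivity radius and finitely many charts, each extending smoothly beyond its closure, such that every closed ball of radius $\rho_0$ lies in one of them. Computations near a pair $(x,y)$ are made in any such chart that contains $\bar B(y,\rho_0)$.

\subsection{Geometric operators}

Let $\cH$ be the space of functions on $T^*M$ that are smooth on $T_0^*M$ and positively homogeneous of degree one in the fibres, with the topology of $C^\infty(S^*M)$. The deterministic part of the equation is fixed as follows.

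\begin{assumption}\label{ass:F}
For $\xi\in T_0^*M$ and a symmetric bilinear form $X$ on $T_{\pi\xi}M$,
\[
F(\xi,X)=\tr(A(\xi)X)+b(\xi).
\]
Here $b\in\cH$, and $A(\xi)$ is a nonnegative symmetric bilinear form on $T^*_{\pi\xi}M$ that is smooth and positively homogeneous of degree zero in $\xi$ and satisfies $A(\xi)(\xi,\cdot)=0$.
\end{assumption}

Mean curvature flow is the case $A(\xi)=g^{-1}-\xi^\sharp\otimes\xi^\sharp/|\xi|^2$, $b=0$. Smooth anisotropic flows and first order equations are also included. In a chart, let $\sigma_1,\dots,\sigma_n$ be the columns of $A^{1/2}$. They are locally Lipschitz on $\{p\neq0\}$ by \cite[Theorem 5.2.3]{SV79}, and
\begin{equation}\label{eq:chart}
F(\dd\varphi,\nabla^2\varphi)=\sum_jD^2\varphi(\sigma_j,\sigma_j)+\tilde b(x,D\varphi),\qquad p\cdot\sigma_j(x,p)=0,
\end{equation}
where $\tilde b$ is smooth and homogeneous of degree one, and includes the Christoffel terms.

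\subsection{Viscosity solutions}

Let $t\mapsto H_t\in\cH$ be continuous and consider
\begin{equation}\label{eq:PDE}
\partial_tu+H_t(\dd u)=F(\dd u,\nabla^2u).
\end{equation}
Solutions are always bounded on bounded time intervals. An upper semi-continuous $u$ is a \emph{viscosity subsolution} if, at each local maximum of $u-\theta$ after the initial time with $\theta\in C^{2,1}$,
\begin{equation}\label{eq:visc}
\partial_t\theta+H_t(\dd\theta)\le F(\dd\theta,\nabla^2\theta)\ \text{ if }\dd\theta\ne0,\qquad
\partial_t\theta\le C|\nabla^2\theta|\ \text{ if }\dd\theta=0,
\end{equation}
where $C$ does not depend on $\theta$. A function $v$ is a supersolution if $-v$ is a subsolution for the \emph{reflected data}
\[
H^-(\xi)=-H(-\xi),\qquad F^-(\xi,X)=-F(-\xi,-X).
\]
Solutions in the usual sense, which is formulated with the semi-continuous envelopes of $F$, satisfy these conditions. We need the following classical facts \cite{CGG91,Ilm92,Gig06}; see Appendix \ref{app:classical}.

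\begin{proposition}\label{prop:classical}
\begin{enumerate}[(a)]
\item If $u$ is a viscosity subsolution and $v$ a viscosity supersolution on $M\times[s,s')$, and $u\le v$ at time $s$, then $u\le v$.
\item For each $f\in C(M)$ there is a continuous solution in the usual sense with initial value $f$.
\item If $u$ is such a solution on an open set, then so is $\chi\circ u$ for continuous nondecreasing $\chi$, and $\one_{\{u\ge c\}}$ is a subsolution.
\end{enumerate}
\end{proposition}

\section{Signals and pathwise solutions}\label{section:signals}

The noise will enter only through its characteristics. We first describe the class of characteristic flows, and then use them to build test functions.

\subsection{Signals}

Let $\cG$ be the group of $C^2$ diffeomorphisms $\Lambda$ of $T_0^*M$ such that
\[
\Lambda(\mu\xi)=\mu\Lambda(\xi)\quad(\mu>0),\qquad \Lambda^*\lambda=\lambda .
\]
With $C^2$ convergence on $S^*M$, it is a metrizable topological group. If $t\mapsto H_t\in\cH$ is continuous, the flow of $\dot x=\partial_pH_t$, $\dot p=-\partial_xH_t$ is a path in $\cG$, by homogeneity and Cartan's formula.

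\begin{definition}
A path obtained in this way is a \emph{regular signal}. A \emph{signal} is a continuous path $\Phi:[0,\infty)\to\cG$ that is a locally uniform limit of regular signals. We write $\Phi_{t,s}=\Phi_t\circ\Phi_s^{-1}$.
\end{definition}

Signals carry the topology of locally uniform convergence. The reflected signal is $\Phi^-_t(\xi)=-\Phi_t(-\xi)$. In the regular case it is generated by $H^-$.

\subsection{Transport of test functions}

\begin{lemma}\label{lem:local}
Let $\varphi$ be $C^2$ near $x_0$ with $\dd\varphi(x_0)\ne0$. For $\Lambda\in\cG$ near $\id$, the formula
\[
(\Lambda_*\varphi)(z)=\varphi(x),\qquad z=\pi\Lambda(\dd\varphi(x)),
\]
defines a function on a fixed neighbourhood of $x_0$, with the following properties.
\begin{enumerate}[(a)]
\item We have $\dd(\Lambda_*\varphi)(z)=\Lambda(\dd\varphi(x))$, and $\Lambda\mapsto\Lambda_*\varphi$ is continuous into $C^2$.
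\item If $\varphi\le\varphi'$ near $x_0$ and $\dd\varphi'(x_0)=\dd\varphi(x_0)$, then $\Lambda_*\varphi\le\Lambda_*\varphi'$ on a fixed neighbourhood of $x_0$, for $\Lambda$ near $\id$.
\item For a regular signal, $\varphi_t=(\Phi_{t,t_0})_*\varphi$ is $C^{2,1}$ and $\partial_t\varphi_t+H_t(\dd\varphi_t)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $x\mapsto z$ is $C^1$-close to the identity, so it is invertible. Invariance of $\lambda$ gives $\Lambda(\dd\varphi(x))\cdot\dd z=\dd\varphi(x)\cdot\dd x$, which implies (a).

For (b), put $\varphi^\tau=\varphi+\tau(\varphi'-\varphi)$ and differentiate $(\Lambda_*\varphi^\tau)(z)=\varphi^\tau(x)$ in $\tau$. By invariance of $\lambda$, the term with $\partial_\tau z$ vanishes. This leaves $(\partial_\tau\Lambda_*\varphi^\tau)(z)=(\varphi'-\varphi)(x)\ge0$.

For (c), differentiate $\varphi_t(z)=\varphi(x)$ in $t$ and use $p\cdot\partial_pH=H$.
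\end{proof}

\subsection{Subflows and solutions}

For $K\subseteq M\times[0,\infty)$ we write $K_t$ for the slice at time $t$.

\begin{definition}\label{def:subflow}
Let $\Phi$ be a signal and $I$ a closed interval. A closed set $K\subseteq M\times I$ is a \emph{subflow} for $\Phi$ if the following hold at every $(x_0,t_0)\in K$ with $t_0>\min I$.
\begin{enumerate}[(i)]
\item $d(x_0,K_t)\to0$ as $t\uparrow t_0$.
\item Let $a\in\RR$, and let $\varphi$ be $C^2$ near $x_0$ with $\varphi(x_0)=0$ and $\dd\varphi(x_0)\neq0$. If
\[
(\Phi_{t,t_0})_*\varphi(x)+a(t-t_0)\ge0
\]
for all $(x,t)\in K$ near $(x_0,t_0)$ with $t\le t_0$, then $a\le F(\dd\varphi(x_0),\nabla^2\varphi(x_0))$.
\end{enumerate}
An upper semi-continuous function $u$ is a \emph{subsolution} for $\Phi$ if all sets $\{u\ge c\}$ are subflows. A function $v$ is a \emph{supersolution} if $-v$ is a subsolution for $\Phi^-$ and $F^-$. A \emph{solution} is a function that is both.
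\end{definition}

\begin{remark}
Let $u$ be a subsolution, let $\psi\in C^1$, and suppose that $u-(\Phi_{t,t_0})_*\varphi-\psi(t)$ has a local maximum at $(x_0,t_0)$, where $\dd\varphi(x_0)\ne0$. Applying (ii) to $\{u\ge u(x_0,t_0)\}$ gives $\psi'(t_0)\le F(\dd\varphi(x_0),\nabla^2\varphi(x_0))$. This is the defining inequality of Lions and Souganidis.
\end{remark}

For regular signals we recover the usual theory. The proof is in Appendix \ref{app:regular}.

\begin{proposition}\label{prop:regular}
Let $\Phi$ be a regular signal generated by $H$.
\begin{enumerate}[(a)]
\item Condition (ii) is equivalent to the following. If $\theta\in C^{2,1}$ satisfies $\theta=0$ and $\dd\theta\neq0$ at $(x_0,t_0)$, and $\theta\ge0$ on $K\cap\{t\le t_0\}$ near that point, then $\partial_t\theta+H_{t_0}(\dd\theta)\le F(\dd\theta,\nabla^2\theta)$ at $(x_0,t_0)$.
\item There are $C,h>0$, depending only on $M$, $F$ and a bound for $H$ on $S^*M\times[s,s']$, such that every subflow on $[s,s']$ satisfies $d(x,K_\tau)^2\le C(t-\tau)$ for $x\in K_t$ and $s\le\tau\le t\le\tau+h$.
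\item If $K$ is a subflow on $[s,s']$, then $\one_K$ is a viscosity subsolution on $[s,s')$.
\item The function in Proposition \ref{prop:classical}(b) is a solution for $\Phi$.
\end{enumerate}
\end{proposition}

\section{Main results}\label{section:main}

We begin with two deterministic statements. Assumption \ref{ass:F} is in force.

\begin{theorem}[Comparison principle]\label{thm:comparison}
Let $u$ be a subsolution and $v$ a supersolution for a signal $\Phi$. If $u\le v$ at time $0$, then $u\le v$ at all times.
\end{theorem}

\begin{theorem}[Existence and stability]\label{thm:existence}
For every signal $\Phi$ and every $f\in C(M)$ there is a unique solution $u=U(\Phi,f)$ with $u(\cdot,0)=f$. It has the following properties.
\begin{enumerate}[(a)]
\item For each $T$, the restriction of $u$ to $[0,T]$ depends only on $f$ and $\Phi|_{[0,T]}$, and it depends continuously on them in the uniform norm.
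\item If $\omega$ is the modulus of continuity of $f$, then $|u(x,t)-u(y,t)|\le\omega(Ld(x,y))$ for $t\le T$, with $L$ independent of $f$.
\item The set $\{u\ge c\}$ is the largest subflow whose initial slice lies in $\{f\ge c\}$. In particular, $\{u=c\}$ depends on $f$ only through $\{f\ge c\}$ and $\{f\le c\}$.
\item $u(\cdot,s+\cdot)=U(\Phi_{s+\cdot,s},u(\cdot,s))$ for every $s\geq0$.
\end{enumerate}
\end{theorem}

Next, let $H_1,H_2,\ldots\in\cH$, with Hamiltonian vector fields $V_k$, and consider
\begin{equation}\label{eq:SPDE}
\dd u+\sum_kH_k(\dd u)\circ\dd B^k_t=F(\dd u,\nabla^2u)\,\dd t,\qquad u(\cdot,0)=f .
\end{equation}
Its characteristics solve $\dd\xi=\sum_kV_k(\xi)\circ\dd B^k$. By a solution of \eqref{eq:SPDE} we mean a solution for the stochastic flow $\Phi$ of this equation.

\begin{theorem}[Stochastic geometric flows]\label{thm:stochastic}
Assume that $\sum_k\|H_k\|^2_{C^j(S^*M)}<\infty$ for all $j$. Then $\Phi$ is almost surely a signal. On this event, \eqref{eq:SPDE} has a unique global solution for every $f\in C(M)$. The solution is adapted. It is the limit in probability, uniformly on bounded time intervals, of the solutions driven by the first $m$ Brownian motions.
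\end{theorem}

\begin{example}
Let $W$ be a centred Gaussian field with covariance $(s\wedge t)\,q(x,y)$, where $q$ is any smooth positive semidefinite kernel. Mercer's expansion gives $W=\sum_ka_kB^k$, and the squared Sobolev norms of the $a_k$ of any given order are summable. So Theorem \ref{thm:stochastic} applies to $H_k(\xi)=a_k(\pi\xi)|\xi|$, and \eqref{eq:smcf} is globally well posed.
\end{example}

Now fix $T>0$ and finitely many $H_1,\dots,H_m\in\cH$. For $z\in C^1([0,T];\RR^m)$, let $u^z$ be the viscosity solution of \eqref{eq:PDE} with $H_t=\sum_k\dot z^k_tH_k$ and initial value $f$. A \emph{geometric rough path} is an element of the closure of the smooth paths in the rough path metric of some fixed order.

\begin{theorem}[Wong--Zakai theorem and large deviations]\label{thm:rough}
The map $z\mapsto u^z\in C(M\times[0,T])$ extends continuously to geometric rough paths of any order. The Stratonovich lift of $B$ is mapped to the solution of \eqref{eq:SPDE}. Moreover:
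\begin{enumerate}[(a)]
\item if $B^{(j)}$ are the dyadic piecewise linear interpolations of $B$, then $u^{B^{(j)}}$ converges almost surely to this solution;
\item the solutions driven by $\sqrt\eps B$ satisfy in $C(M\times[0,T])$ the large deviation principle with speed $1/\eps$ and good rate function
\[
I(u)=\inf\Big\{\frac12\int_0^T|\dot z_t|^2\,\dd t\ \Big|\ z\in H^1([0,T];\RR^m),\ z_0=0,\ u^z=u\Big\}.
\]
\end{enumerate}
\end{theorem}

Finally, for a short time homogeneity can be dropped. Let $N$ be a connected closed Riemannian manifold. Let $h_1,\dots,h_m,\beta$ be arbitrary smooth functions on $T^*N$, and let $\alpha(\xi)$ be a nonnegative symmetric bilinear form on $T^*_{\pi\xi}N$ that is smooth in $\xi\in T^*N$. Consider
\begin{equation}\label{eq:general}
\partial_tw+\sum_kh_k(\dd w)\dot z^k=\tr(\alpha(\dd w)\nabla^2w)+\beta(\dd w),\qquad w(\cdot,0)=w_0 .
\end{equation}

\begin{theorem}[Arbitrary smooth Hamiltonians]\label{thm:general}
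Let $w_0$ be Lipschitz. For every geometric rough path there are a neighbourhood $\mathcal Z$ and a time $T_0>0$ with the following property. For each $C^1$ path $z\in\mathcal Z$, equation \eqref{eq:general} has a unique viscosity solution on $[0,T_0]$ that is uniformly Lipschitz in space. The map $z\mapsto w$ extends continuously from $\mathcal Z\cap C^1$ to $\mathcal Z$, with values in $C(N\times[0,T_0])$.
\end{theorem}

\section{The transported distance and its connection to comparison}\label{section:distance}

\subsection{Strategy}

For $\Lambda,\tilde\Lambda\in\cG$, $\xi\in S^*M$ and $r>0$, put
\[
P=\Lambda(G^r\xi),\qquad Q=\tilde\Lambda(\xi),\qquad \Gamma_{\Lambda,\tilde\Lambda}(\xi,r)=(\pi P,\pi Q)\in M\times M .
\]
Wherever $\Gamma_{\Lambda,\tilde\Lambda}$ is a diffeomorphism, we define the \emph{transported distance} $\Psi$ by $\Psi(\Gamma_{\Lambda,\tilde\Lambda}(\xi,r))=r$. Both $\Lambda$ and $\tilde\Lambda$ preserve $\lambda$, so \eqref{eq:dr} gives
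\begin{equation}\label{eq:key}
\dd_x\Psi=P,\qquad\dd_y\Psi=-Q .
\end{equation}
For $\Lambda=\tilde\Lambda=\id$, this is \eqref{eq:KRV}. If $\Lambda$ and $\tilde\Lambda$ run through two signals, the two covectors in \eqref{eq:key} follow the respective characteristics. This is the cancellation of \eqref{eq:obstacle}, in a form that involves no time derivative.

What remains is the effect of $F$. In a chart it is measured by
\[
\cE\Psi=\sum_jD^2\Psi(e_j,e_j)+\tilde b(x,P)-\tilde b(y,Q),\qquad e_j=\big(\sigma_j(x,P),\sigma_j(y,Q)\big).
\]
We first show that $\cE\Psi\le C\Psi$ at all small scales when $\Lambda=\tilde\Lambda$. At a fixed scale, this survives a perturbation of the pair. We then show that a slowly shrinking $\Psi$-neighbourhood of a subflow for one signal is a subflow for every nearby regular signal. To the latter, the classical comparison principle applies.

\subsection{Estimates for the transported distance}

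Put $r_0=\rho_0/2$.

\begin{lemma}\label{lem:one}
There are $C_0\ge1$ and an open neighbourhood $\cU$ of $\id$ in $\cG$ with the following property. For $\Lambda\in\cU$, the map $\Gamma_{\Lambda,\Lambda}$ is a $C^2$ diffeomorphism from $S^*M\times(0,r_0)$ onto an open set containing $\{0<d\le r_0/2\}$. On this open set,
\[
\tfrac23\Psi\le d\le\tfrac32\Psi,\qquad \cE\Psi\le C_0\Psi .
\]
\end{lemma}

\begin{proof}
\textit{Step 1: Polar coordinates.} Let $(x,y)=\Gamma_{\Lambda,\Lambda}(\xi,r)$. For $\Lambda$ near $\id$, the map $(\xi,r)\mapsto\Exp_y^{-1}x$ is $C^2$ on $S^*M\times[0,r_0]$, and it vanishes at $r=0$. By Taylor's formula,
\[
\Exp_y^{-1}x=rV_\Lambda(\xi,r),
\]
where $V_\Lambda$ is $C^1$ up to $r=0$ and $\Lambda\mapsto V_\Lambda$ is continuous from $\cG$ into $C^1$. Since $V_{\id}=\xi^\sharp$, the map
\[
\Theta_\Lambda(\xi,r)=\big(V_\Lambda/|V_\Lambda|,\ r|V_\Lambda|\big)\in SM\times[0,\infty)
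\]
is $C^1$-close to $(\xi,r)\mapsto(\xi^\sharp,r)$.

We choose $\cU$ so that $\frac23\le|V_\Lambda|\le\frac32$, the elements of $\cU$ are bounded in $C^2$, and $\Theta_\Lambda$ is an embedding whose inverse has uniformly bounded derivative. We also require $\frac12\le|\Lambda\xi|\le2$ on $S^*M$. The map $\Theta_\Lambda$ sends boundary points $r=0$ to boundary points, and interior points to interior points. Hence the image of $S^*M\times[0,r_0)$ meets the connected set $SM\times[0,r_0/2]$ in a nonempty, relatively open and closed subset, and so contains it. This proves all claims except the bound on $\cE\Psi$.

\textit{Step 2: First derivatives.} Work in a chart. Let $(v,w)$ be a tangent vector at $(x,y)$ with
\[
|v|+|w|\le C,\qquad |v-w|\le Cr,
\]
and denote the derivative in this direction by $\delta$. We can write $\Exp_y^{-1}x=\mathsf B(x,y)(x-y)$ with a smooth matrix $\mathsf B$, so $\delta\Exp_y^{-1}x=O(r)$. The length of $\Exp_y^{-1}x$ is $d(x,y)\ge\frac23r$. Hence $\delta d=O(r)$, and the corresponding unit vector in $SM$ has derivative $O(1)$. Applying $\Theta_\Lambda^{-1}$ gives $|\delta\xi|+|\delta r|=O(1)$. The identity $r=d/|V_\Lambda|$ then improves this to $\delta r=O(r)$.

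In the chart, the fibre components of $P$ and $Q$ satisfy $P-Q=rR(\xi,r)$, where $R$ is uniformly bounded in $C^1$, again by Taylor's formula. Therefore
\[
P-Q=O(r),\qquad\delta Q=O(1),\qquad\delta(P-Q)=O(r).
\]

\textit{Step 3: The Hessian.} By \eqref{eq:key},
\[
D^2\Psi\big((v,w),(v,w)\big)=\delta P\cdot v-\delta Q\cdot w=\delta(P-Q)\cdot v+\delta Q\cdot(v-w)=O(r).
\]
Since $|x-y|+|P-Q|=O(r)$ and $\sigma_j$ is Lipschitz, this applies to $(v,w)=e_j$. Likewise $\tilde b(x,P)-\tilde b(y,Q)=O(r)$.
\end{proof}

Put $\eps_0=r_0/50$ and $\cA_\eps=\{\eps/10\le d\le10\eps\}\subseteq M\times M$.

\begin{lemma}\label{lem:two}
For each $\eps\in(0,\eps_0]$ there is an open set $\cV_\eps\subseteq\cG\times\cG$, containing $(\Lambda,\Lambda)$ for all $\Lambda\in\cU$, with the following properties. For $(\Lambda,\tilde\Lambda)\in\cV_\eps$, the map $\Gamma_{\Lambda,\tilde\Lambda}$ is an embedding of $S^*M\times[\eps/40,40\eps]$ whose image contains $\cA_\eps$ in its interior. The function $\Psi\in C^2(\cA_\eps)$ depends continuously on the pair, and on $\cA_\eps$,
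\begin{equation}\label{eq:two}
\tfrac12d<\Psi<2d,\qquad\cE\Psi<2C_0\Psi .
\end{equation}
\end{lemma}

\begin{proof}
The embedding property and \eqref{eq:two} hold for the pairs $(\Lambda,\Lambda)$ by Lemma \ref{lem:one}. On the compact set $S^*M\times[\eps/40,40\eps]$, the map $\Gamma_{\Lambda,\tilde\Lambda}$ depends continuously on the pair in $C^2$. Being an embedding that covers a neighbourhood of $\cA_\eps$ is an open condition, and the inverse on $\cA_\eps$ varies continuously in $C^2$. So the strict inequalities \eqref{eq:two} are open conditions too.
\end{proof}

We extend $\Psi$ by $0$ on $\{d<\eps/10\}$ and by $\infty$ on $\{d>10\eps\}$. For $r\in[\eps/2,\eps]$, it follows from \eqref{eq:two} that
\begin{equation}\label{eq:sandwich}
\{d\le\eps/4\}\subseteq\{\Psi\le r\}\subseteq\{d\le2\eps\},
\end{equation}
and that $\{\Psi=r\}$ lies in the interior of $\cA_\eps$. Moreover, $\{\Psi\le r\}$ is closed and $\{\Psi<r\}$ is open, jointly in $(x,y)$, $r$ and the pair $(\Lambda,\tilde\Lambda)$.

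\subsection{Neighbourhoods of subflows}

Put $h_0=1/(4C_0)$.

\begin{proposition}\label{prop:dilation}
Let $0<\eps\le\eps_0$ and $s<s'\le s+h_0$. Let $\Phi$ be a signal and $\tilde\Phi$ a regular signal such that $(\Phi_{t,s},\tilde\Phi_{t,s})\in\cV_\eps$ for $t\in[s,s']$. Write $\Psi_t$ for the transported distance of this pair, and put $r(t)=\eps(1-2C_0(t-s))$. If $K$ is a subflow for $\Phi$ on $[s,s']$, then
\[
\tilde K=\big\{(y,t)\ \big|\ \Psi_t(x,y)\le r(t)\text{ for some }x\in K_t\big\}
\]
is a subflow for $\tilde\Phi$ on $[s,s']$.
\end{proposition}

\begin{proof}
We have $r(t)\in[\eps/2,\eps]$, so $\tilde K$ is closed. Fix $(y_0,t_0)\in\tilde K$ with $t_0>s$. Put $r_*=r(t_0)$, and choose $x_0\in K_{t_0}$ with $\Psi_{t_0}(x_0,y_0)\le r_*$.

\textit{Step 1: Condition (i).} Since $\dd_y\Psi_{t_0}\ne0$ on $\cA_\eps$, there are points $y'$ arbitrarily close to $y_0$ with $\Psi_{t_0}(x_0,y')<r_*$. Condition (i) for $K$ gives $x_t\in K_t$ with $x_t\to x_0$ as $t\uparrow t_0$. Hence $y'\in\tilde K_t$ for all $t<t_0$ close to $t_0$.

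\textit{Step 2: Preparing the test function.} Let $\tilde H$ generate $\tilde\Phi$, and let $\theta$ be a test function for $\tilde K$ at $(y_0,t_0)$, as in Proposition \ref{prop:regular}(a). Put $\varphi=\theta(\cdot,t_0)$ and
\[
a=\partial_t\theta(y_0,t_0)+\tilde H_{t_0}(\dd\varphi(y_0)).
\]
We have to prove $a\le F(\dd\varphi(y_0),\nabla^2\varphi(y_0))$.

The point $y_0$ is a local minimum of $\varphi$ on $\{\Psi_{t_0}(x_0,\cdot)\le r_*\}$, and $\dd\varphi(y_0)\neq0$. Hence $\Psi_{t_0}(x_0,y_0)=r_*$, and $\dd\varphi(y_0)$ is a positive multiple of $Q_0=-\dd_y\Psi_{t_0}(x_0,y_0)$. After scaling $\theta$, we may assume $\dd\varphi(y_0)=Q_0$. The form $D^2\varphi+D_y^2\Psi_{t_0}$ is nonnegative on $\ker Q_0$. By adding $\kappa|y-y_0|^2$ to $\theta$, and letting $\kappa\downarrow0$ at the end, we may assume that it is positive definite there.

Put $\varphi_t=(\tilde\Phi_{t,t_0})_*\varphi$. By Lemma \ref{lem:local}(c),
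\begin{equation}\label{eq:theta}
\theta(y,t)=\varphi_t(y)+(a+o(1))(t-t_0)\qquad\text{as }(y,t)\to(y_0,t_0).
\end{equation}

\textit{Step 3: A test function for $K$.} Consider the equations
\begin{equation}\label{eq:lagrange}
\dd\varphi_t(y)+\mu\,\dd_y\Psi_t(x,y)=0,\qquad\Psi_t(x,y)=r
\end{equation}
for the unknowns $(y,\mu)$ near $(y_0,1)$. They are $C^1$ in $(x,r,y,\mu)$, with derivatives that are jointly continuous in all variables, including $t$. By Step 2, the Jacobian in $(y,\mu)$ is invertible at the base point. So there is a locally unique solution $(y,\mu)(x,t,r)$ near $(x_0,t_0,r_*)$. It is continuous, and $C^1$ in $(x,r)$. The point $y(x,t,r)$ minimizes $\varphi_t$ near $y_0$ subject to $\Psi_t(x,\cdot)=r$.

Define $\psi(x,t,r)=\varphi_t(y(x,t,r))$. Differentiation and \eqref{eq:lagrange} give
\begin{equation}\label{eq:envelope}
\dd_x\psi=\mu\,\dd_x\Psi_t,\qquad\partial_r\psi=-\mu .
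\end{equation}
Thus $\hat\varphi=\psi(\cdot,t_0,r_*)$ is $C^2$, vanishes at $x_0$, and has differential $P_0=\dd_x\Psi_{t_0}(x_0,y_0)\ne0$ there.

\textit{Step 4: Cancellation of the noise.} We claim that, near $(x_0,t_0)$,
\begin{equation}\label{eq:commute}
\psi(\cdot,t,r_*)=(\Phi_{t,t_0})_*\hat\varphi .
\end{equation}
Take $x$ near $x_0$, and let $(y,\mu)$ solve \eqref{eq:lagrange} at $(x,t_0,r_*)$. Write $\Gamma_t$ for the map associated with $(\Phi_{t,s},\tilde\Phi_{t,s})$, and let $(x,y)=\Gamma_{t_0}(\xi,r_*)$. By \eqref{eq:key}, \eqref{eq:lagrange} and \eqref{eq:envelope},
\[
\dd\varphi(y)=\mu\,\tilde\Phi_{t_0,s}\xi,\qquad\dd\hat\varphi(x)=\mu\,\Phi_{t_0,s}G^{r_*}\xi .
\]
Put $(x_t,y_t)=\Gamma_t(\xi,r_*)$. By homogeneity,
\[
x_t=\pi\Phi_{t,t_0}(\dd\hat\varphi(x)),\qquad y_t=\pi\tilde\Phi_{t,t_0}(\dd\varphi(y)).
\]
Lemma \ref{lem:local}(a) and \eqref{eq:key} now give
\[
\dd\varphi_t(y_t)=\mu\,\tilde\Phi_{t,s}\xi=-\mu\,\dd_y\Psi_t(x_t,y_t).
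\]
So $(y_t,\mu)$ solves \eqref{eq:lagrange} at $(x_t,t,r_*)$. Consequently $\psi(x_t,t,r_*)=\varphi_t(y_t)=\varphi(y)=\hat\varphi(x)$, which is \eqref{eq:commute}.

\textit{Step 5: The inequality for $K$.} Let $(x,t)\in K$ be near $(x_0,t_0)$, with $t\le t_0$. Then $y(x,t,r(t))\in\tilde K_t$, so $\theta\ge0$ at this point. By \eqref{eq:theta}, \eqref{eq:envelope} and \eqref{eq:commute},
\begin{align*}
0&\le\psi(x,t,r(t))+(a+o(1))(t-t_0)\\
&=(\Phi_{t,t_0})_*\hat\varphi(x)+(a+2C_0\eps+o(1))(t-t_0).
\end{align*}
Since $t-t_0\le0$, condition (ii) for $K$ applies with every constant below $a+2C_0\eps$. Therefore
\begin{equation}\label{eq:ineqK}
a+2C_0\eps\le F(P_0,\nabla^2\hat\varphi(x_0)).
\end{equation}

\textit{Step 6: The curvature terms.} Consider the function
\[
(x,y)\mapsto\varphi(y)+\Psi_{t_0}(x,y)-r_*-\hat\varphi(x).
\]
It vanishes together with its differential at $(x_0,y_0)$. By the minimizing property in Step 3, it is nonnegative on the hypersurface $\{\Psi_{t_0}=r_*\}$ near that point. So its Hessian is nonnegative on the tangent space $\{(v,w)\mid P_0\cdot v=Q_0\cdot w\}$. By \eqref{eq:chart}, this space contains the vectors $e_j$. Summing over $j$ and using \eqref{eq:two}, we get
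\[
F(P_0,\nabla^2\hat\varphi(x_0))\le F(Q_0,\nabla^2\varphi(y_0))+\cE\Psi_{t_0}(x_0,y_0)\le F(Q_0,\nabla^2\varphi(y_0))+2C_0\eps .
\]
Together with \eqref{eq:ineqK}, this completes the proof.
\end{proof}

\subsection{The main estimate}

For two functions $u$ and $v$, put
\[
m_\eps(t)=\max\{u(x,t)-v(y,t)\mid d(x,y)\le\eps\}.
\]

\begin{lemma}\label{lem:step}
In the setting of Proposition \ref{prop:dilation}, let $u$ be a subsolution for $\Phi$, and let $v$ be a continuous viscosity solution for $\tilde\Phi$. Then $m_{\eps/4}(t)\le m_{2\eps}(s)$ for $t\in[s,s']$.
\end{lemma}

\begin{proof}
Fix $c\in\RR$, and apply Proposition \ref{prop:dilation} to $K=\{u\ge c\}$. Put $c'=c-m_{2\eps}(s)$. By \eqref{eq:sandwich}, $v\ge c'$ on $\tilde K_s$. Consider the function that equals $c'$ on $\tilde K$ and a sufficiently negative constant elsewhere. It is a viscosity subsolution by Proposition \ref{prop:regular}(c), and it lies below $v$ at time $s$. Proposition \ref{prop:classical}(a) gives $v\ge c'$ on $\tilde K_t$ for $t<s'$. This extends to $t=s'$ by condition (i) and the continuity of $v$.

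Now let $d(x,y)\le\eps/4$ and take $c=u(x,t)$. Then $y\in\tilde K_t$ by \eqref{eq:sandwich}, so $v(y,t)\ge u(x,t)-m_{2\eps}(s)$.
\end{proof}

\begin{proposition}\label{prop:estimate}
Let $\Phi$ be a signal and $T>0$. There is an integer $J$ such that, for each $\eps\in(0,\eps_0]$, there is an open neighbourhood $\cW_\eps$ of $\Phi$, determined by restrictions to $[0,T]$, with the following property. If $u$ is a subsolution for a signal in $\cW_\eps$, and $v$ is a continuous viscosity solution for a regular signal in $\cW_\eps$, then
\begin{equation}\label{eq:estimate}
m_{8^{-J}\eps}(t)\le m_\eps(0),\qquad0\le t\le T .
\end{equation}
\end{proposition}

\begin{proof}
Choose $0=s_0<\dots<s_J=T$ with $s_{i+1}-s_i\le h_0$ and $\Phi_{t,s_i}\in\cU$ for $t\in[s_i,s_{i+1}]$. This choice does not involve $\eps$. Put $\delta_i=8^{-i}\eps/2$. The pairs $(\Phi_{t,s_i},\Phi_{t,s_i})$ with $t\in[s_i,s_{i+1}]$ form a compact subset of the open set $\cV_{\delta_i}$. So there is a neighbourhood $\cW_\eps$ of $\Phi$ such that any two of its elements satisfy the hypothesis of Proposition \ref{prop:dilation} on $[s_i,s_{i+1}]$ at scale $\delta_i$, for every $i$. Since $\delta_i/4=2\delta_{i+1}$, repeated use of Lemma \ref{lem:step} gives \eqref{eq:estimate}.
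\end{proof}

\section{Proofs of the main results}\label{section:proofs}

\subsection{Comparison and existence, Theorems \ref{thm:comparison} and \ref{thm:existence}}

Fix a signal $\Phi$, a time $T$, and $f\in C(M)$ with modulus of continuity $\omega$. Let $\Phi^j\to\Phi$ be regular signals, and let $u^j$ be the corresponding viscosity solutions with initial value $f$. By Proposition \ref{prop:regular}(d), they are solutions in the sense of Definition \ref{def:subflow}.

\textit{Step 1: Convergence.} For $i,j$ large, \eqref{eq:estimate} gives $|u^i-u^j|\le\omega(\eps)$ on $M\times[0,T]$. So $u^j$ converges uniformly to a continuous function $u=U(\Phi,f)$. By the same estimate, the limit does not depend on the sequence, and on $[0,T]$ it depends only on $\Phi|_{[0,T]}$.

Passing to the limit once more, we get $|U(\Phi',f)-U(\Phi,f)|\le\omega(\eps)$ on $M\times[0,T]$ for all $\Phi'\in\cW_\eps$. Proposition \ref{prop:classical}(a) gives $|U(\Phi',f)-U(\Phi',f')|\le\|f-f'\|_\infty$. This proves Theorem \ref{thm:existence}(a).

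Applying \eqref{eq:estimate} to the pair $(u^j,u^j)$ gives (b) for $d(x,y)\le8^{-J}\eps_0$. For larger distances we increase $L$ and use $\min f\le u\le\max f$.

\textit{Step 2: The limit satisfies (i).} Fix $c$ and work on $[0,T]$. Put
\[
K=\{u\ge c\},\qquad K^j=\{u^j\ge c-\|u^j-u\|_\infty\}.
\]
Then $K\subseteq K^j$, and every limit point of a sequence with $j$-th term in $K^j$ lies in $K$.

Let $\rho>0$ and $\eps=\min\{\eps_0,\rho/4\}$. The set $\cV_\eps$ is open and contains $(\id,\id)$. So there is $h\in(0,h_0]$ such that $(\Phi^j_{t,s},\id)\in\cV_\eps$ for all large $j$ and $0\le t-s\le h$. Apply Proposition \ref{prop:dilation} to $K^j$, with the constant signal $\id$ as $\tilde\Phi$. After decreasing $h$ independently of $j$, Proposition \ref{prop:regular}(b) and \eqref{eq:sandwich} give
\[
d(x,K^j_s)\le2\eps+\sqrt{Ch}\le\rho,\qquad x\in K^j_t,\quad0\le t-s\le h .
\]
Letting $j\to\infty$, we get $d(x,K_s)\le\rho$ for $x\in K_t$. This proves (i).

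\textit{Step 3: The limit satisfies (ii).} Let $\varphi$ and $a$ be as in (ii) at a point $(x_0,t_0)\in K$. For $\kappa>0$, put $\varphi^\kappa=\varphi+\kappa|x-x_0|^2$ and
\[
\theta=(\Phi_{t,t_0})_*\varphi^\kappa+(a-\kappa)(t-t_0).
\]
Define $\theta^j$ in the same way with $\Phi^j$. Let $Z=\bar B(x_0,\rho)\times[t_0-\rho,t_0]$ with $\rho$ small. By Lemma \ref{lem:local}(b), $\theta>0$ on $K\cap Z$ except at $(x_0,t_0)$. By Lemma \ref{lem:local}(a), $\theta^j\to\theta$ uniformly on $Z$, together with two space derivatives.

Let $(x_j,t_j)$ minimize $\theta^j$ on $K^j\cap Z$. The minimum is at most $\theta^j(x_0,t_0)=0$, so $(x_j,t_j)\to(x_0,t_0)$. Proposition \ref{prop:regular}(a) and Lemma \ref{lem:local}(c) give
\[
a-\kappa\le F(\dd\theta^j,\nabla^2\theta^j)(x_j,t_j).
\]
Letting $j\to\infty$ and then $\kappa\downarrow0$ proves (ii). So $u$ is a subsolution. The same argument for the reflected data shows that it is a supersolution.

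\textit{Step 4: Comparison.} Let $\underline u$ be a subsolution and $\overline v$ a supersolution with $\underline u\le\overline v$ at time $0$. By Hahn's insertion theorem for semi-continuous functions, there is a continuous $f$ between their initial values. Apply \eqref{eq:estimate} to $\underline u$ and $u^j$. This gives $\underline u\le u^j+\omega(\eps)$ for large $j$, and hence $\underline u\le U(\Phi,f)$. By reflection, $U(\Phi,f)\le\overline v$. This proves Theorem \ref{thm:comparison} and uniqueness.

Finally, let $K$ be a subflow with $K_0\subseteq\{f\ge c\}$. The function that equals $c$ on $K$ and a sufficiently negative constant elsewhere is a subsolution below $f$ at time $0$. So $K\subseteq\{u\ge c\}$, which together with its reflected version proves (c). Part (d) follows from uniqueness. \qed

\subsection{Rough and stochastic signals, Theorems \ref{thm:stochastic} and \ref{thm:rough}}

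Identify $T_0^*M$ with $S^*M\times\RR$ through $\log|\xi|$. By homogeneity, the vector fields $V_k$ do not depend on the last coordinate. After embedding $S^*M$ in a Euclidean space, a fixed linear extension procedure turns them into smooth vector fields with $\|V_k\|_{C^j_b}\le C_j\|H_k\|_{C^{j+1}(S^*M)}$.

\begin{proof}[Proof of Theorem \ref{thm:rough}]
We use the continuity theorem for rough flows \cite[Section 11.2]{FV10}. For $C_b^\infty$ vector fields, it states that the rough differential equation generates a flow of smooth diffeomorphisms. The flow and its space derivatives depend continuously on the geometric rough path, uniformly in time and locally uniformly in space.

Homogeneity and invariance of $\lambda$ pass to limits. Extending paths constantly after time $T$, we obtain a continuous map from geometric rough paths to signals. Its composition with $U(\cdot,f)$ is the required extension.

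The lifts of $B^{(j)}$ converge almost surely to the Stratonovich lift of $B$, whose rough flow is the Stratonovich flow \cite[Chapters 13 and 17]{FV10}. This gives (a). By Theorem \ref{thm:existence}(d), $u^{B^{(j)}}$ is the function obtained by solving \eqref{eq:PDE} on successive dyadic intervals.

By \cite{LQZ02}, the lifts of $\sqrt\eps B$ satisfy the large deviation principle in the $p$-variation topology for $2<p<3$. The good rate function is $\frac12\int_0^T|\dot z|^2\dd t$ on lifts of Cameron--Martin paths, and infinite elsewhere. The contraction principle gives (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stochastic}]
In It\^o form, the characteristic equation has diffusion coefficient $(V_k)_k$ and drift $\frac12\sum_kDV_k\,V_k$. By assumption, both are bounded with all derivatives, the former as an $\ell^2$-valued function. So the equation generates a flow $\Phi$ of smooth diffeomorphisms \cite[Section 4.6]{Kun90}.

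Let $\Phi^{(m)}$ be the flow with the sums truncated at $m$. The truncated coefficients converge in every $C_b^j$. Apply the Burkholder--Davis--Gundy and Gronwall inequalities successively to the flow and to its space derivatives. This gives
\[
\sup_{\xi\in S^*M}\mathbb E\sup_{t\le T}\big|D^j(\Phi^{(m)}_t-\Phi_t)(\xi)\big|^q\to0
\]
for all $j$ and $q\ge2$. By Sobolev's inequality, $\Phi^{(m)}\to\Phi$ in probability in $C([0,T];C^2(S^*M))$.

Each $\Phi^{(m)}$ is almost surely a signal by the previous proof, and a subsequence converges almost surely. So $\Phi$ is almost surely a signal. The remaining claims follow from Theorem \ref{thm:existence} and its part (a).
\end{proof}

\subsection{General Hamiltonians, Theorem \ref{thm:general}}

Let $L$ be the Lipschitz constant of $w_0$. Multiply $h_k$, $\alpha$ and $\beta$ by a nonnegative smooth compactly supported function on $T^*N$ that equals one for $|p|\le8(1+L)+1$. For $z\in C^1$, the truncated equation has a continuous viscosity solution $w$ by the standard theory \cite{CIL92}. We keep the same notation for the truncated coefficients.

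\textit{Step 1: A geometric equation.} Put $M=N\times\RR/\ZZ$, with last coordinate $\zeta$. For a covector $\xi=(x,\zeta;p,\eta)$ with $\eta\ne0$, put $\bar p=-p/\eta$ and $Ev=(v,\bar p(v))$, and define
\[
H_k(\xi)=-\eta\,h_k(x,\bar p),\qquad b(\xi)=-\eta\,\beta(x,\bar p),\qquad A(\xi)=E\,\alpha(x,\bar p)E^{\mathsf T}.
\]
Because of the truncation, these extend smoothly by zero to $\eta=0$, $p\ne0$. They satisfy Assumption \ref{ass:F}, since $E^{\mathsf T}\xi=0$. They also coincide with their reflections.

The function $w(x,t)-\zeta$ solves \eqref{eq:PDE} on $N\times\RR$. Indeed, a test function $\theta$ for it has $\partial_\zeta\theta=-1$ at the contact point. Its level set is therefore the graph of a function $\psi(x,t)$, which is a test function for $w$. At the contact point, $\partial_t\psi=\partial_t\theta$, $\dd\psi=\dd_x\theta$ and $\nabla^2\psi=E^{\mathsf T}\nabla^2\theta\,E$.

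Let $\chi(\zeta)$ be the distance from $\zeta$ to $\ZZ$, truncated to the range $[\frac18,\frac38]$. This function is locally monotone. By Proposition \ref{prop:classical}(c) and the reflection symmetry, $u=\chi(w-\zeta)$ is a viscosity solution on $M$. Its initial value is $(1+L)$-Lipschitz.

\textit{Step 2: A gradient bound.} Choose $T_0\le h_0$ and $\mathcal Z$ such that the signal of every path in $\mathcal Z$ stays in $\cU$ on $[0,T_0]$. For $z\in\mathcal Z\cap C^1$, Lemma \ref{lem:step} applies to the pair $(u,u)$ for every $\eps\le\eps_0$. So $u(\cdot,t)$ is $8(1+L)$-Lipschitz for $t\le T_0$. Since $\chi$ has slope one near $\frac14$, the same holds for $w(\cdot,t)$. Hence $w$ solves the original equation \eqref{eq:general}.

\textit{Step 3: Conclusion.} The map $c\mapsto\chi(c-\cdot)$ is an embedding of the circle into $C(\RR/\ZZ)$. So $u$ determines $w$ modulo $\ZZ$, continuously, and $w$ is the continuous lift that starts at $w_0$. The continuous extension now follows from Theorem \ref{thm:rough}.

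Any two solutions that are uniformly Lipschitz in space solve a common truncated equation. They agree by Step 1 and Proposition \ref{prop:classical}(a). \qed

\appendix

\section{Appendix: The deterministic theory}\label{app:classical}

We prove Proposition \ref{prop:classical}(a), since \eqref{eq:visc} is weaker than the usual condition. The only input from the main text is Lemma \ref{lem:one} for $\Lambda=\id$.

Suppose that $u>v$ somewhere. For small $\delta>0$, the function
\[
u(x,t)-v(y,t)-\frac{d(x,y)^4}{\gamma}-\frac{\delta}{s'-t}
\]
has a maximum that is bounded below by a positive constant, uniformly in $\gamma$. As $\gamma\downarrow0$, the maximizers satisfy $d^4/\gamma\to0$ and eventually $t>s$.

Apply the parabolic theorem on sums \cite[Theorem 8.3]{CIL92} in a chart. Its boundedness hypothesis follows from \eqref{eq:visc}. For each $\kappa>0$, we get limiting jets $(\tau_1,p,X)$ of $u$ and $(\tau_2,q,Y)$ of $v$. Here $(p,-q)$ is the gradient of $d^4/\gamma$, and with $\mathsf D$ its Hessian,
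\[
\tau_1-\tau_2\ge\frac{\delta}{(s'-s)^2},\qquad-\Big(\frac1\kappa+\|\mathsf D\|\Big)I\le\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\le\mathsf D+\kappa\mathsf D^2 .
\]

If $x=y$, then $p=q=0$ and $\mathsf D=0$. By \eqref{eq:visc}, $\tau_1\le C/\kappa$ and $\tau_2\ge-C/\kappa$, which is impossible for large $\kappa$.

If $x\ne y$, put $\mu=4d^3/\gamma$. The vectors $e_j$ are tangent to the level sets of $d$. Evaluating the matrix inequality on them and letting $\kappa\downarrow0$, we find
\[
\frac{\delta}{(s'-s)^2}\le\mu\,\cE d+H_t(y,q)-H_t(x,p)\le C\mu d=4C\,\frac{d^4}{\gamma}.
\]
This is impossible for small $\gamma$.

Part (b) follows from (a) by Perron's method, with barriers $f'\pm Ct$ for smooth approximations $f'$ of $f$ from above and below. Part (c) is the relabelling invariance of geometric equations. Both arguments are local; see \cite[Chapters 2 and 4]{Gig06}.

\section{Appendix: Proof of Proposition \ref{prop:regular}}\label{app:regular}

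\textit{(a)} Put $\varphi=\theta(\cdot,t_0)$ and $a=\partial_t\theta+H_{t_0}(\dd\theta)$, evaluated at $(x_0,t_0)$. By Lemma \ref{lem:local}(c),
\[
\theta=(\Phi_{t,t_0})_*\varphi+(a+o(1))(t-t_0).
\]
So (ii) applies with every constant below $a$, which gives the stated inequality. Conversely, the test functions in (ii) belong to $C^{2,1}$.

\textit{(b)} Choose $C$ larger than $|H_t(\dd\varphi)|+|F(\dd\varphi,\nabla^2\varphi)|$ for all functions $\varphi=d(x,\cdot)^2$ on the punctured balls of radius $\rho_0$. Put $h=\rho_0^2/(2C)$. Let $x\in K_t$, and for small $\gamma>0$ define
\begin{equation}\label{eq:barrier}
\theta(y,t')=d(x,y)^2-C(t-t')-2\gamma .
\end{equation}
Suppose that $\theta>0$ on $K_\tau$. Since $\theta(x,t)<0$, there is a first time $t_0\in(\tau,t]$ at which $K$ meets $\{\theta\le0\}$. By (i), $\theta\ge0$ on $K_{t_0}$. At the contact point, $0<d(x,y)<\rho_0$, so $\dd\theta\ne0$. Then (a) contradicts the choice of $C$. Hence $d(x,K_\tau)^2\le C(t-\tau)+2\gamma$, and we let $\gamma\downarrow0$.

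\textit{(c)} Let $\one_K-\theta$ have a local maximum at $(x_0,t_0)$. If this point is not in $K$, then it is a local minimum of $\theta$, and \eqref{eq:visc} is immediate. Otherwise $\theta\ge\theta(x_0,t_0)$ on $K$ near the point. If $\dd\theta\neq0$, we apply (a). If $\dd\theta=0$, then (b) provides $y_\tau\in K_\tau$ with $d(x_0,y_\tau)^2\le C(t_0-\tau)$, and
\[
0\le\theta(y_\tau,\tau)-\theta(x_0,t_0)\le(t_0-\tau)\big(-\partial_t\theta+C|\nabla^2\theta|+o(1)\big).
\]
This gives \eqref{eq:visc}.

\textit{(d)} Let $K=\{u\ge c\}$, so that $\one_K$ is a viscosity subsolution on $[0,\infty)$.

To check (i), let $x\in K_t$, and take $\theta$ from \eqref{eq:barrier}. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,-\gamma]$ and $\chi=1$ on $[0,\infty)$. By the choice of $C$ and Assumption \ref{ass:F}, $\chi\circ\theta$ is a smooth supersolution from time $\tau$ until slightly after $t$. It vanishes at $(x,t)$. By Proposition \ref{prop:classical}(a), it cannot lie above $\one_K$ at time $\tau$. So $K_\tau$ meets $\{\theta<0\}$, and letting $\gamma\downarrow0$ gives (i).

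To check (ii), let $\theta$ be a test function as in (a). Then $\one_K-\theta$ has a local maximum at $(x_0,t_0)$ relative to $\{t\le t_0\}$. Add $|x-x_0|^4+(t-t_0)^2+j\big((t-t_0)^+\big)^3$ to $\theta$. For large $j$, this produces unrestricted local maxima that converge to $(x_0,t_0)$. The last term has a nonnegative time derivative, so \eqref{eq:visc} gives the inequality in (a) in the limit.

Thus $u$ is a subsolution for $\Phi$, and by reflection it is a supersolution. \qed

\end{document}
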